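\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\mf}[1]{\mathbf{#1}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Phase separation: smooth interfaces and sharp estimates]{Phase separation in systems of coupled elliptic equations: smooth convergence of the interfaces and sharp decay estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

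\begin{abstract}
We study bounded sequences of positive solutions to
\[
-\Delta u_{i,\beta}=f_{i,\beta}(x,u_{i,\beta})-\beta u_{i,\beta}\sum_{j\ne i}a_{ij}u_{j,\beta}^2
\]
as $\beta\to+\infty$, in any dimension and for any number of components. Near the regular part of the limiting free boundary, we show that the interfaces converge in $C^{1,\alpha}$, and in $C^\infty$ when the nonlinearities are smooth. This proves a conjecture of K.~Wang, who had obtained uniform Lipschitz bounds. We also find the limit of $\beta^{1/4}u_{i,\beta}$ on the interface. Finally, we prove two optimal estimates at singular points. For $f_{i,\beta}\equiv0$, solutions lie within $C\beta^{-1/4}$ of a segregated harmonic configuration. For smooth nonlinearities, they are at most $C\beta^{-3/10}$ on the singular part of the interface.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the fine structure of solutions to the competitive system
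\begin{equation}\tag{$P_\beta$}\label{P}
\begin{cases}
-\Delta u_{i,\beta}=f_{i,\beta}(x,u_{i,\beta})-\beta u_{i,\beta}\sum_{j\ne i}a_{ij}u_{j,\beta}^2&\text{in }\Omega\\
u_{i,\beta}>0&\text{in }\Omega,
\end{cases}\qquad i=1,\dots,k,
\end{equation}
along a sequence $\beta\to+\infty$. Here $\Omega\subset\R^N$ is a domain, $N,k\ge2$, and $a_{ij}=a_{ji}>0$. The choice $f_{i,\beta}=\mu_is^3-\lambda_{i,\beta}s$ gives the Gross--Pitaevskii model for mixtures of Bose--Einstein condensates. The compactness of bounded sequences and the structure of their segregated limits are well understood \cite{CL,DWZ,NTTV,STTZ,SZ1,TT}. We consider three questions about large but finite $\beta$:
\begin{itemize}
\item how regular the interface between the components is, uniformly in $\beta$;
\item how small the densities are on it;
\item how far a solution is from a segregated configuration.
\end{itemize}

In dimension one, Berestycki, Lin, Wei and Zhao \cite{BLWZ} showed that the densities have size $\beta^{-1/4}$ on the interface. The higher-dimensional theory was started by Soave and Zilio \cite{SZ2}, for $N\le4$. Near regular points of the limiting free boundary, they proved that the interfaces are uniformly Reifenberg flat and that the densities lie between $c_\eta\beta^{-1/4-\eta}$ and $C\beta^{-1/4}$. They asked whether $\eta$ can be removed and whether the interfaces are uniformly $C^{1,\alpha}$. For $f_{i,\beta}\equiv0$ and $a_{ij}=1$, Wang \cite{W3} removed $\eta$ and proved that the interfaces are uniformly Lipschitz. He conjectured uniform $C^{m,\alpha}$ bounds for every $m$, and noted that his method does not reach $C^{1,\alpha}$. Particular families of planar solutions with a smooth limiting interface were constructed in \cite{KPV}. For general solutions we know of no improvement on \cite{W3}.

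As in \cite{SZ2}, we always assume the following.
\begin{itemize}
\item[(F)] The functions $f_{i,\beta}\in C^1(\Omega\times[0,\infty))$ converge locally uniformly to $C^1$ functions $f_i$, and $f_{i,\beta}(x,s)/s$ is bounded for bounded $s$, uniformly in $x$ and $\beta$.
\item[(U)] The sequence $\mf u_\beta=(u_{1,\beta},\dots,u_{k,\beta})$ is bounded in $L^\infty(\Omega)$ and converges locally uniformly to some $\mf u_\infty\not\equiv\mf0$.
\end{itemize}
For higher regularity we add, for an integer $m\ge1$:
\begin{itemize}
\item[(F$_m$)] the $f_{i,\beta}$ are bounded in $C^m$ on compact subsets of $\Omega\times[0,\infty)$.
\end{itemize}
We write (F$_\infty$) if this holds for every $m$, as in the Gross--Pitaevskii case.

The free boundary $\Gamma=\{\mf u_\infty=\mf0\}$ consists of a regular part $\mathcal R$ and a relatively closed singular part $\Sigma$ of dimension at most $N-2$. Near a point of $\mathcal R$, after relabelling,
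\begin{equation}\label{reg}
\mf u_\infty=(w_\infty^+,w_\infty^-,0,\dots,0),\qquad w_\infty\in C^1,\quad\nabla w_\infty\ne0.
\end{equation}

\begin{definition}[\cite{SZ2}]
The \emph{interface} $\Gamma_\beta$ is the set where $\max_iu_{i,\beta}$ is attained by at least two components. Its \emph{singular part} $\Sigma_\beta$ is the set where the maximum is attained by at least three components, or by two components with the same gradient.
\end{definition}

\subsection{Main results: uniform regularity of the interfaces}
Let $0\in\mathcal R$. We label the components as in \eqref{reg}, choose coordinates $x=(x',x_N)$ in which $\nabla w_\infty(0)$ is a positive multiple of $e_N$, and set $w_\beta=u_{1,\beta}-u_{2,\beta}$.

\begin{theorem}\label{thm:reg}
There is a cylinder $\mathcal C=\{|x'|<R,\ |x_N|<R\}$ such that, for $\beta$ large, $\Sigma_\beta\cap\mathcal C=\emptyset$ and
\[
\Gamma_\beta\cap\mathcal C=\{w_\beta=0\}\cap\mathcal C=\{(x',\gamma_\beta(x')):|x'|<R\}.
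\]
For every $\alpha\in(0,1)$, the functions $\gamma_\beta$ converge in $C^{1,\alpha}(\{|x'|\le R\})$ to the function whose graph is $\Gamma\cap\mathcal C$. Under \emph{(F$_m$)} they converge in $C^{m+1,\alpha}$. The radius $R$ does not depend on $m$ or $\alpha$.
\end{theorem}

This answers the question in \cite{SZ2} and contains the conjecture in \cite{W3}.

\subsection{Main results: asymptotic estimates}
Let $(U,V)$ be the positive solution of $U''=UV^2$, $V''=U^2V$ in $\R$ with $V(s)=U(-s)$ and $U'(+\infty)=1$. Let $P_\beta=\beta\sum_{i<j}a_{ij}u_{i,\beta}^2u_{j,\beta}^2$. The gradients $\nabla w_\beta$ do not converge uniformly \cite[Proposition 1.16]{SZ2}, but the following corrected gradients do:
\begin{equation}\label{q}
\mf q_\beta:=\big(|\nabla\mf u_\beta|^2-P_\beta\big)^{1/2}\frac{\nabla w_\beta}{|\nabla w_\beta|}.
\end{equation}

\begin{theorem}\label{thm:exact}
In the setting of Theorem \ref{thm:reg}, $\mf q_\beta\to\nabla w_\infty$ uniformly in $\mathcal C$. Moreover, uniformly on $\Gamma_\beta\cap\mathcal C$,
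\[
(a_{12}\beta)^{1/4}u_{1,\beta}=U(0)|\nabla w_\infty|^{1/2}+o(1),\qquad\nabla w_\beta=2U'(0)\nabla w_\infty+o(1).
\]
\end{theorem}

The next two results hold across the singular set. Let $\mathbb T$ be the union of the nonnegative coordinate half-axes of $\R^k$. Following \cite{CTV}, let $\cS(D)$ be the class of continuous $\mf v:D\to\mathbb T$ such that each $v_i$ is subharmonic and each $v_i-\sum_{j\ne i}v_j$ is superharmonic. These are the harmonic maps into the tree $\mathbb T$. No rate can hold for $\mf u_\beta-\mf u_\infty$, since $\mf u_\beta$ may be translated by vectors that tend to $0$ slowly. The relevant quantity is the distance from $\cS$.

\begin{theorem}\label{thm:rate}
Let $f_{i,\beta}\equiv0$ and $B_{2r}(x)\Subset\Omega$. For $\beta$ large there are $\mf v_\beta\in\cS(B_r(x))$ with
\[
\|\mf u_\beta-\mf v_\beta\|_{L^\infty(B_r(x))}\le C\beta^{-1/4}.
\]
\end{theorem}

By Theorem \ref{thm:exact}, this rate is optimal whenever $B_r(x)$ meets $\mathcal R$.

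\begin{theorem}\label{thm:sing}
Assume \emph{(F$_\infty$)} and let $K\Subset\Omega$. For $\beta$ large,
\[
\sum_{i=1}^ku_{i,\beta}\le C\beta^{-3/10}\qquad\text{on }\Sigma_\beta\cap K.
\]
\end{theorem}

In \cite[Theorem 1.9]{SZ2} the bound is $C_\eta\beta^{-3/10+\eta}$. It requires $a_{ij}=1$, but not (F$_\infty$). The exponent $3/10$ is attained. Indeed, \cite[Theorem 1.6]{BTWW} provides a positive solution $\mf v$ in $\R^2$, with $k=3$, $\beta=a_{ij}=1$ and $f_i=0$, such that $v_1(0)=v_2(0)=v_3(0)$ and $r^{-4}\int_{\pa B_r}|\mf v|^2$ has a finite positive limit. One then takes $\mf u_\beta=\beta^{-3/10}\mf v(\beta^{1/5}\,\cdot)$ in a ball.

\subsection*{Strategy, structure of the paper and notation}
We use $w_\beta$ as a coordinate. This is the partial hodograph transform, a classical tool for free boundaries \cite{KN}. The key observation is that, in these variables, the energy density is \emph{pointwise uniformly convex} near the one-dimensional solution, with constants independent of $\beta$. The thin layer then appears only through coefficients that are rough in one variable, as in the theory of laminates \cite{CKV,DK}. A point selection argument, of the kind used in \cite{Wh}, shows that this a priori estimate applies at a fixed scale. We rely on Wang's classification of entire solutions \cite{W1,W2}, but not on \cite{W3}. For uniform estimates on Allen--Cahn layers, obtained by other methods, see \cite{CC,WW}.

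Section \ref{sec:pre} collects preliminaries and Section \ref{sec:blow} contains the blow-up analysis. The linear estimates are in Section \ref{sec:lin}. Theorems \ref{thm:reg} and \ref{thm:exact} are proved in Section \ref{sec:reg}, and Theorems \ref{thm:rate} and \ref{thm:sing} in Section \ref{sec:sing}.

Constants $c,C>0$ do not depend on $\beta$, and we pass to subsequences in compactness arguments without comment. We write $\mf u$, $w=u_1-u_2$, $P$, $\mf q$ for a single solution and its associated quantities, and $|\mf v|_1=\sum_i|v_i|$. We fix $\Lambda$ with $|f_{i,\beta}(x,u_{i,\beta})|\le\Lambda u_{i,\beta}$, taking $\Lambda=0$ exactly when all the $f_{i,\beta}$ vanish.

\section{Preliminaries}\label{sec:pre}

\subsection{Monotonicity formulae}
Set
\[
H(\mf u,x,r)=r^{1-N}\int_{\pa B_r(x)}|\mf u|^2,\qquad E(\mf u,x,r)=r^{2-N}\int_{B_r(x)}\big(|\nabla\mf u|^2+P\big),
\]
and $\cN=E/H$, with $P=0$ for segregated functions. The following form of Almgren's formula holds in every dimension (compare \cite{BTWW,SZ1}).

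\begin{lemma}\label{lem:alm}
There is $C_N$ such that, for solutions of \eqref{P}:
\begin{itemize}
\item[(a)] $(1+\cN(r))^{-1}-C_N\Lambda r^2$ is non-increasing;
\item[(b)] $2\cN-C_N\Lambda r^2(1+\cN)\le rH'/H\le4\cN+C_N\Lambda r^2(1+\cN)$;
\item[(c)] an entire solution with $\Lambda=0$ and $\cN(\mf u,0,\cdot)\le1$ grows at most linearly.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Pi=r^{2-N}\int_{B_r}P$ and $I=rH'/2$. The divergence theorem, the Pohozaev identity and the Poincar\'e inequality $r^{-N}\int_{B_r}|\mf u|^2\le C(E+H)$ give
\[
I=E+\Pi+O(\vartheta),\qquad rE'=2r^{3-N}\int_{\pa B_r}|\pa_r\mf u|^2+2\Pi+O(\vartheta),
\]
where $\vartheta=\Lambda r^2(E+H)$. The first identity proves (b). The first term in $rE'$ is at least $2I^2/H$, and $I(I-E)\ge E(I-E)\ge-CE\vartheta$. Hence
\[
r\cN'\ge2\Pi/H-C\Lambda r^2(1+\cN)^2,
\]
which proves (a). In case (c) we get $\int_1^\infty2\Pi/(rH)\,dr\le1$, so $H(r)\le Cr^2$ for $r\ge1$. We conclude by subharmonicity.
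\end{proof}

We shall also use the standard comparison estimate
\begin{equation}\label{decay}
0\le v\le M,\ \ \Delta v\ge Kv\ \text{ in }B_r\quad\Longrightarrow\quad v\le CMe^{-c\sqrt Kr}\ \text{ in }B_{r/2}.
\end{equation}

\subsection{Segregated configurations}
We recall the following facts from \cite{CL,CTV,DWZ,NTTV,STTZ,TT}. The gap in (S2) is from \cite{ST}; see also \cite[Sections 1 and 2.2]{SZ2}.
\begin{itemize}
\item[(S1)] Under (F), a locally bounded sequence of solutions with $\beta\to\infty$ has a subsequence converging locally uniformly and in $H^1_\loc$ to a $\mathbb T$-valued limit, and $P_\beta\to0$ in $L^1_\loc$. If all $f_i$ vanish, the limit belongs to $\cS$.
\item[(S2)] Let $\mf v\not\equiv\mf0$ be such a limit, or an element of $\cS$. Its zero set has empty interior, and $\cN(\mf v,x,r)$ is bounded for small $r$, locally uniformly in $x$. At a zero $x$, either $\cN(\mf v,x,0^+)=1$ (regular point) or $\cN(\mf v,x,0^+)\ge3/2$ (singular point). Near a regular point $\mf v$ has the form \eqref{reg}. The singular set is relatively closed and has Hausdorff dimension at most $N-2$.
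\item[(S3)] Elements of $\cS$ satisfy an interior Lipschitz estimate in terms of their supremum. For nontrivial ones, $rH'=2\cN H$, and $\cN$ is non-decreasing and is constant only for homogeneous functions. Every Lipschitz map from a sphere to $\mathbb T$ has a continuous extension to the ball that belongs to $\cS$.
\end{itemize}

If $\mf v,\mf v'\in\cS$, then $|\mf v-\mf v'|_1$ is subharmonic (compare \cite{GS,WZ}). Indeed, near a point where $v_i>v_i'$ it equals $v_i-(v_i'-\sum_{j\ne i}v_j')$, and $v_i$ is harmonic there.

Call a ball $B^*\Subset\Omega$ \emph{admissible} if there is $\bar C$ such that, for $\beta$ large and all $B_r(x)\subset B^*$,
\[
\cN(\mf u_\beta,x,r)\le\bar C,\qquad C_N\Lambda r^2(1+\bar C)\le1.
\]
By (S1), (S2) and Lemma \ref{lem:alm}(a), every point is the centre of an admissible ball. If $\Lambda=0$, every ball $B^*\Subset\Omega$ is admissible. In an admissible ball,
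\begin{equation}\label{doub}
-1\le rH'/H\le4\bar C+1.
\end{equation}
Since $-\Delta u_{i,\beta}\le\Lambda u_{i,\beta}$, it follows that the \emph{normalized rescalings}
\begin{equation}\label{resc}
\mf u_\beta(x+r\,\cdot)/H(\mf u_\beta,x,r)^{1/2}
\end{equation}
are bounded in $B_\rho$ by a constant depending only on $\rho<\rho'$, whenever $\rho'>1$ and $B_{\rho'r}(x)\subset B^*$. They solve \eqref{P} with $\beta r^2H$ and $\Lambda r^2$ in place of $\beta$ and $\Lambda$. Also, for $x$ in a compact subset of $B^*$ and $\beta$ large, \eqref{doub} gives a unique radius $\ell=\ell_\beta(x)$ with $\beta\ell^2H(\ell)=1$. It tends to $0$ uniformly in $x$, and
\begin{equation}\label{ell}
\beta r^2H(r)\ge r/\ell\qquad\text{for }r\ge\ell.
\end{equation}

\subsection{Entire solutions}
By \cite{BLWZ,BTWW}, the positive solution of $U''=UV^2$, $V''=U^2V$ is unique up to translation, scaling and exchange of the components. It satisfies $U'>0>V'$, and $V,V',UV\to0$ at $+\infty$. Thus $U'^2+V'^2-U^2V^2=1$. As $V$ is decreasing,
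\[
U'(s)^2=\int_{-\infty}^s2UU'V^2\ge U(s)^2V(s)^2,
\]
and by symmetry $-V'\ge UV$. Therefore
\begin{equation}\label{1d}
U'-V'\ge2UV,\qquad1\le U'-V'\le2,\qquad U+V\ge c(1+|U-V|).
\end{equation}

\begin{theorem}[\cite{W1,W2}, {\cite[Corollary 1.12]{ST}}]\label{thm:class}
Let $\mf v$ be a nonnegative solution of $\Delta v_i=v_i\sum_{j\ne i}a_{ij}v_j^2$ in $\R^N$, with at most linear growth and at least two nontrivial components. Then exactly two components are nontrivial, and they depend on one variable only.
\end{theorem}

\section{Blow-up near the regular part}\label{sec:blow}

In Sections \ref{sec:blow}--\ref{sec:reg} we assume that \eqref{reg} holds near the closure of a ball $B=B_{R_0}$. Replacing $\beta$ by $a_{12}\beta$, we take $a_{12}=1$, and we put $\eps=\beta^{-1/4}$. For $q\in\R^N\setminus\{0\}$ we have the planar solutions
\[
\mf U_{q,\eps}(x)=\eps|q|^{1/2}(U,V,0,\dots,0)\Big(\frac{q\cdot x}{\eps|q|^{1/2}}\Big).
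\]
To a solution $\mf u$ we associate the vector
\[
\cJ\mf u=\big((\nabla u_i)_i;\ (\eps^{-2}u_iu_j)_{i<j}\big).
\]
At points where $w=\eps\tau$, the value of $\cJ\mf U_{q,\eps}$ is
\[
J_q(\tau)=\big(U'(s)q,V'(s)q,0,\dots;\ |q|U(s)V(s),0,\dots\big),\qquad|q|^{1/2}(U-V)(s)=\tau.
\]
The map $(q,\tau)\mapsto J_q(\tau)$ extends continuously to $\tau=\pm\infty$. The field $\mf q$ in \eqref{q} is a smooth function of $\cJ\mf u$ where it is defined and nonzero, and it equals $q$ when $\cJ\mf u=J_q(\tau)$. The rescaling $\mf u(x_0+r\,\cdot)/(ar)$ replaces $\eps$ by $\eps/(r\sqrt a)$, and it divides each of $\cJ\mf u$, $\mf q$ and $J_{\mf q}(w/\eps)$ by $a$.

The next lemma is essentially contained in \cite{SZ2}. We include a proof because we need it for all $N$, with control of the indices.

\begin{lemma}\label{lem:blow}
Let $x_\beta^*\in\Gamma_\beta$ converge to $\bar x\in\bar B$, and let $\ell_\beta=\ell_\beta(x^*_\beta)\le r_\beta\to0$. Up to a subsequence, the rescalings \eqref{resc} at $(x^*_\beta,r_\beta)$ behave as follows, for some $q\ne0$.
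\begin{itemize}
\item[(i)] If $r_\beta/\ell_\beta$ is bounded, their parameters converge to some $\bar\eps>0$, and they converge in $C^1_\loc(\R^N)$ to $\mf U_{q,\bar\eps}$.
\item[(ii)] If $r_\beta/\ell_\beta\to\infty$, their parameters $\eps$ tend to $0$, and they converge locally uniformly to $((q\cdot x)^+,(q\cdot x)^-,0,\dots,0)$.
\end{itemize}
\end{lemma}

\begin{proof}
The behaviour of the parameters follows from \eqref{doub} and \eqref{ell}. Since $\bar x\in\mathcal R$, (S1) and Lemma \ref{lem:alm}(a) give $\limsup\cN(\mf u_\beta,x_\beta^*,\rho_\beta)\le1$ whenever $\rho_\beta\to0$. So the rescalings converge to some $\mf v\not\equiv\mf0$ with $\cN(\mf v,0,\cdot)\le1$, and $\max_iv_i(0)$ is attained twice.

In case (i) this maximum is positive by the strong maximum principle, so Lemma \ref{lem:alm}(c) and Theorem \ref{thm:class} apply. In case (ii), $\mf v\in\cS$ and $\mf v(0)=\mf0$. By (S2) and (S3), $\mf v$ is homogeneous of degree one and $0$ is a regular point. In both cases $\mf v$ has the stated form up to the labelling of its two nontrivial components, and these have the same $L^2$ norm on $\pa B_1$.

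To identify the labels, set
\[
\pi_\beta(r)=\min_{i=1,2}\int_{\pa B_r(x^*_\beta)}u_{i,\beta}^2\Big/\int_{\pa B_r(x^*_\beta)}|\mf u_\beta|^2.
\]
Along any radii $\ell_\beta\le\rho_\beta\to0$, the only possible limits of $\pi_\beta(\rho_\beta)$ are $0$ and $1/2$, and $1/2$ corresponds to the labels $\{1,2\}$. By \eqref{reg}, $\pi_\beta(\rho_\beta)\to1/2$ if $\rho_\beta\ge r_\beta$ tends to $0$ slowly enough. If $\pi_\beta(r_\beta)\to0$, there would be intermediate radii with $\pi_\beta=1/4$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:point}
For $\beta$ large, $\mf q_\beta$ is defined, continuous and nonzero in $\bar B$. Moreover:
\begin{itemize}
\item[(a)] $|\cJ\mf u_\beta-J_{\mf q_\beta}(w_\beta/\eps)|=o(|\mf q_\beta|)$ and $|\mf u_\beta|\le C|\mf q_\beta|$, uniformly in $\bar B$;
\item[(b)] $\mf q_\beta\to\nabla w_\infty$ locally uniformly in $\bar B\setminus\Gamma$;
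\item[(c)] if $B_{r_\beta}(x_\beta)\subset B$ and $r_\beta\to0$, then along a subsequence there are $a_\beta>0$ and $q\ne0$ with $\mf q_\beta(x_\beta+r_\beta x)/a_\beta\to q$ for a.e.\ $x\in B_1$.
\end{itemize}
\end{proposition}

\begin{proof}
Suppose that solutions with $\eps\to0$ converge uniformly in an open set to a limit with $v_1>0$. By \eqref{decay} and gradient estimates, the other components and their gradients are locally $O(e^{-c/\eps^2})$, and the first component converges in $C^1_\loc$. Hence, locally uniformly,
\begin{equation}\label{away}
w/\eps\to+\infty,\qquad\cJ\mf u\to(\nabla v_1,0,\dots,0).
\end{equation}
The case $v_2>0$ is symmetric. This proves (b).

For the other claims it suffices to consider sequences $x_\beta\to\bar x\in\bar B$ and $0\le r_\beta\to0$, with $r_\beta=0$ for (a). If $\bar x\notin\Gamma$, we use \eqref{away}. Let $\bar x\in\Gamma$. Each neighbourhood of $\bar x$ eventually contains points where $u_{1,\beta}$ is the largest component and points where $u_{2,\beta}$ is. Thus $d_\beta=\dist(x_\beta,\Gamma_\beta)\to0$. We apply Lemma \ref{lem:blow} at a nearest point $x_\beta^*\in\Gamma_\beta$, with radius $\rho_\beta=\max\{r_\beta,d_\beta,\ell_\beta\}$. The images of $x_\beta$ converge to some $\hat x\in\bar B_1$.

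In case (i), all claims follow from $C^1_\loc$ convergence and scaling. The ratio $|\mf u_\beta|/|\mf q_\beta|$ at $x_\beta$ is $O(\rho_\beta)$. In case (ii), \eqref{away} gives the same conclusions at points converging to a limit outside the hyperplane $\{q\cdot x=0\}$. If $r_\beta/\rho_\beta$ has a positive limit, this proves (c). Otherwise $\rho_\beta=d_\beta$ for $\beta$ large, and a single component is the largest throughout $B_{d_\beta}(x_\beta)$. Then $B_1(\hat x)$ does not meet the hyperplane, and (a) and (c) follow.
\end{proof}

\section{Linear estimates}\label{sec:lin}

Let $(y,t)\in\R^{N-1}\times\R$ and let $\eps>0$ be arbitrary. For $\R^k$-valued $\phi$, set
\[
\omega(t)=\eps^{-2}(\eps+|t|),\qquad\cD\phi=(\nabla\phi_1,\dots,\nabla\phi_k,\omega\phi_2,\dots,\omega\phi_k).
\]
The operator $\cD$ commutes with $y$-derivatives, and dilations only change the value of $\eps$. The weight satisfies
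\begin{equation}\label{omega}
|(1/\omega)'|\le1,\qquad\Big|\int_s^t\omega\Big|\ge\tfrac14\,\omega(s)|t-s|.
\end{equation}
A measurable matrix $A$ is \emph{elliptic} if $|A|\le1/\lambda$ and $AY\cdot Y\ge\lambda|Y|^2$, for a fixed $\lambda>0$. In this section the constants do not depend on $\eps$ or on the centres of the balls and intervals.

\begin{lemma}\label{lem:ode}
Let $\phi,\Phi$ be absolutely continuous on a bounded interval $I$, with values in $\R^k$, and let $Y=(\phi',\omega\phi_2,\dots,\omega\phi_k)$. Suppose that $\mathsf A(t)$ is elliptic and
\[
(\Phi,\Psi_2,\dots,\Psi_k)=\mathsf AY+\mathsf F,\qquad\Phi_1'=G_1,\qquad\Phi_j'=\omega\Psi_j+G_j\quad(j\ge2).
\]
Then, on the concentric interval of half the length,
\[
|Y|\le C\big(\|Y\|_{L^2(I)}+\|\mathsf F\|_{L^\infty(I)}+\|G\|_{L^1(I)}\big),\qquad C=C(\lambda,k,|I|).
\]
\end{lemma}

\begin{proof}
We may assume that $|I|=4$ and that the three norms are at most $1$. Subtracting a primitive of $G$ from $\Phi$ and $\mathsf F$, we reduce to $G=0$ and $|\mathsf F|\le C$. Then $\Phi_1$ is a constant, and $|\Phi_1|\le C$. For $Q=\sum_{j\ge2}\Phi_j\phi_j$ we have $(\Phi,\Psi)\cdot Y=\Phi_1\phi_1'+Q'$. Hence
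\begin{equation}\label{Q}
c|Y|^2\le Q'+C,\qquad|Q|\le C(1+|Y|^2)/\omega.
\end{equation}

Fix $s$ in the middle half of $I$. Let $\omega_0=\max\{1,\omega(s)\}$ and $I_s=\{|t-s|\le1/(2\omega_0)\}$. By \eqref{omega}, $\omega\le2\omega_0$ on $I_s$. We claim that $\int_{I_s}|Y|^2\le C/\omega_0$. This is clear if $\omega_0=1$. Otherwise, let $\chi$ be a cut-off supported in $\{|t-s|<1\}$ and equal to $1$ for $|t-s|\le1/2$, and let
\[
\mathsf e(t)=\exp\Big(-\kappa\Big|\int_s^t\omega\Big|\Big)\le e^{-\kappa\omega_0|t-s|/4}.
\]
We multiply the first inequality in \eqref{Q} by $\chi\mathsf e$ and integrate by parts. Since $1/\omega\le2$ on the support of $\chi$,
\[
c\int\chi\mathsf e|Y|^2\le C\int\chi\mathsf e+C\kappa\int\chi\mathsf e(1+|Y|^2)+Ce^{-\kappa\omega_0/8}.
\]
For a small fixed $\kappa$ this proves the claim, because $\mathsf e\ge e^{-\kappa}$ on $I_s$.

Let $\Xi=(\Phi_j,\omega\phi_j)_{j\ge2}$. As $|\omega'|\le\omega^2$, we have $|\Xi|+|\Xi'|/\omega\le C(1+|Y|)$. Thus
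\[
|\Xi(s)|\le|I_s|^{-1}\int_{I_s}|\Xi|+\int_{I_s}|\Xi'|\le C\omega_0\int_{I_s}(1+|Y|)\le C.
\]
The diagonal block of $\mathsf A$ acting on $\phi'$ is uniformly invertible, so $|Y|\le C(1+|\Xi|)$.
\end{proof}

We consider weak solutions $\phi\in H^1$ of
\begin{equation}\label{lin}
\int(A\,\cD\phi+F)\cdot\cD\varphi=\int g\cdot\varphi\qquad\text{for all }\varphi\in C_c^\infty.
\end{equation}
Suppose that $\Theta=A\cD\phi+F$ has $y$-derivatives in $L^2$, and that $g\in L^2$. Then, for a.e.\ $y$, the function $\phi(y,\cdot)$ satisfies the system in Lemma \ref{lem:ode}, with
\begin{equation}\label{slice}
|\mathsf F|\le C(|F|+|\nabla_y\phi|),\qquad|G|\le C(|g|+|\nabla_y\Theta|).
\end{equation}
Here $\Phi_i$ and $\Psi_j$ are the components of $\Theta$ paired with $\pa_t\varphi_i$ and $\omega\varphi_j$.

Write $[F]_D=(|D|^{-1}\int_D|F|^2)^{1/2}$. We use Shen's form \cite[Theorem 4.2.3]{Sh} of the real-variable method of Caffarelli and Peral \cite{CP}, in the following special case.

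\begin{theorem}\label{thm:shen}
Given $p\in(2,\infty)$ and $C_0>0$, there is $\eta>0$ with the following property. Let $D_0$ be a ball, $G\in L^2(4D_0)$ and $F\in L^p(4D_0)$. Suppose that for every ball $D$ with $4D\subset4D_0$ one has $|G|\le G_1+G_2$ in $2D$, where
\[
[G_1]_{2D}\le C_0[F]_{4D}+\eta[G]_{4D},\qquad\sup_{2D}G_2\le C_0\big([F]_{4D}+[G]_{4D}\big).
\]
Then $\|G\|_{L^p(D_0)}\le C(\|G\|_{L^2(4D_0)}+\|F\|_{L^p(4D_0)})$, with $C=C(N,p,C_0,|D_0|)$.
\end{theorem}

\begin{proposition}\label{prop:Lp}
For every $p\in(2,\infty)$ there is $\delta_p>0$ with the following property. Let $\phi$ solve \eqref{lin} with $g=0$ in a ball $D_R$ of radius $R$. Suppose that $A(y,t)$ and $A_0(t)$ are elliptic and $|A-A_0|\le\delta_p$. Then
\[
\|\cD\phi\|_{L^p(D_{R/8})}\le C\big(\|\phi\|_{L^2(D_R)}+\|F\|_{L^p(D_R)}\big),\qquad C=C(N,k,\lambda,p,R).
\]
\end{proposition}

\begin{proof}
Testing with $\chi^2\phi$ gives the Caccioppoli inequality
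\begin{equation}\label{cacc}
\int\chi^2|\cD\phi|^2\le C\int\big(|\nabla\chi|^2|\phi|^2+\chi^2|F|^2\big).
\end{equation}

\noindent\textbf{Step 1)} \emph{If $A=A_0$ and $F=0$ in a ball $2D$, then $\sup_D|\cD\phi|\le C[\cD\phi]_{2D}$.}

By scaling, assume that $D$ has radius $1$ and $[\cD\phi]_{2D}=1$. By difference quotients, all $y$-derivatives of $\phi$ solve the same system. Since $|\nabla_y\phi|\le|\cD\phi|$, repeated use of \eqref{cacc} bounds every $\pa_y^\mu\cD\phi$ in $L^2_\loc(2D)$. By the Sobolev embedding in $y$, these functions are bounded in $L^\infty_yL^2_t$ on small cubes centred in $D$. This applies to $\nabla_y\phi$ and $\pa_t\nabla_y\phi$, so $\nabla_y\phi$ is bounded. Now \eqref{slice} and Lemma \ref{lem:ode} bound the remaining components of $\cD\phi$.

\smallskip\noindent\textbf{Step 2)} \emph{Conclusion.}

For $4D\subset D_{R/2}$, let $\psi\in H^1_0(4D)$ solve \eqref{lin} with coefficients $A_0$, with $g=0$, and with $F+(A-A_0)\cD\phi$ in place of $F$. Then
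\[
[\cD\psi]_{4D}\le C[F]_{4D}+C\delta_p[\cD\phi]_{4D},
\]
and Step 1 applies to $\phi-\psi$. We conclude by \eqref{cacc} and Theorem \ref{thm:shen}, with $G_1=|\cD\psi|$ and $G_2=|\cD(\phi-\psi)|$.
\end{proof}

\section{Uniform regularity of the interfaces}\label{sec:reg}

\subsection{The hodograph transform and convexity}
Let $\mf u$ be a solution in $B_1$, with $\eps>0$ not necessarily small. We call it \emph{$\delta$-flat} if
\[
|\cJ\mf u-J_{e_N}(w/\eps)|\le\delta\qquad\text{in }B_1.
\]
We always take $\delta\le\delta_0$, with $\delta_0$ small depending only on $N$, $k$ and $(a_{ij})$. Put $\tau=w/\eps$, $n=\eps^{-2}u_1u_2$ and $S=u_1+u_2=\eps\sqrt{\tau^2+4n}$. By \eqref{1d} and flatness,
\begin{equation}\label{flat}
\tfrac12\le\pa_Nw\le|\nabla w|\le3,\qquad S\ge c(\eps+|w|),\qquad u_j<\max\{u_1,u_2\}\quad(j\ge3).
\end{equation}
The last inequality follows from $Su_j\le2\delta\eps^2\le C\delta S^2$.

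The map $x\mapsto(y,t)=(x',w(x))$ is therefore bi-Lipschitz. Its image contains a ball of fixed radius $\rho_0$ centred at $(0,w(0))$. Write its inverse as $x_N=h(y,t)$, and regard the $u_i$ as functions of $(y,t)$. Our unknowns are
\[
\mf z=(z_1,\dots,z_k)=(h,\min\{u_1,u_2\},u_3,\dots,u_k),\qquad Z=\cD\mf z.
\]
Thus $u_1=z_2+t^+$ and $u_2=z_2+t^-$. Set $b=\pa_th$, $h_y=\nabla_yh$, $\xi_i=\pa_tu_i$ and $\zeta_i=\nabla_yu_i$. Note that $\xi_1-\xi_2=1$ and $\zeta_1=\zeta_2$. We have
\begin{gather*}
(h_y,b)=\frac{(-\nabla_{x'}w,1)}{\pa_Nw},\qquad\xi_i=\frac{\pa_Nu_i}{\pa_Nw},\qquad\zeta_i=\nabla_{x'}u_i-\xi_i\nabla_{x'}w,\\
\omega z_2=\frac{1+|\tau|}{2}\big(\sqrt{\tau^2+4n}-|\tau|\big),\qquad\omega z_j=\frac{1+|\tau|}{\sqrt{\tau^2+4n}}\,\eps^{-2}Su_j\quad(j\ge3).
\end{gather*}
By \eqref{flat}, $Z$ is a bounded function of $(\tau,\cJ\mf u)$, Lipschitz in $\cJ\mf u$ uniformly in $\tau$. In particular $|Z-Z_0(t)|\le C\delta$, where $Z_0$ corresponds to $\mf U_{e_N,\eps}$.

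In the new variables, $(|\nabla\mf u|^2+P)\,dx=L(t,Z)\,dy\,dt$, with
\begin{equation}\label{L}
L=\sum_{i=1}^k\Big(b\Big|\zeta_i-\frac{\xi_i}{b}h_y\Big|^2+\frac{\xi_i^2}{b}\Big)+bP.
\end{equation}
Each product $\eps^{-2}u_iu_j$, $i\neq j$, is a polynomial in $\omega z_2,\dots,\omega z_k$ with bounded coefficients. Indeed $t^+t^-=0$ and, for $i,j\ge2$,
\[
\eps^{-2}z_iz_j=\frac{\eps^2}{(\eps+|t|)^2}(\omega z_i)(\omega z_j),\qquad\eps^{-2}t^\pm z_j=\frac{t^\pm}{\eps+|t|}\,\omega z_j.
\]
So all $Z$-derivatives of $L$ are bounded near $Z_0(t)$, uniformly in $t$ and $\eps$.

Replacing $\mf z$ by $\mf z+s\varphi$ changes $u_i(x)$, to first order in $s$, by $\varphi_{\max\{i,2\}}-\varphi_1\pa_Nu_i$. Differentiating the energy and using \eqref{P}, we obtain
\begin{equation}\label{EL}
\int L_Z(t,Z)\cdot\cD\varphi=\int\mf g\cdot\varphi\qquad\text{for all }\varphi\in C_c^\infty,
\end{equation}
where $\mf g=2\big(-\sum_if_i\xi_i,\ b(f_1+f_2),\ bf_3,\dots,bf_k\big)$ and $f_i$ stands for $f_{i,\beta}(x,u_i)$.

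\begin{lemma}\label{lem:convex}
If $\delta_0$ is small, $L_{ZZ}(t,Z)$ is elliptic, with a constant independent of $\eps$.
\end{lemma}

\begin{proof}
The third derivatives of $L$ are bounded, so it suffices to consider $Z=Z_0(t)$. There $h_y=0$, $\zeta_i=0$, $z_j=0$ for $j\ge3$, and $b\in[1/2,1]$. We denote increments by dots and put $\bar\xi=(\xi_1+\xi_2)/2$. The quadratic part of the $i$-th summand in \eqref{L} is
\[
b|\dot\zeta_i-\xi_i\dot h_y/b|^2+b^{-1}(\dot\xi_i-\xi_i\dot b/b)^2.
\]
Since $\xi_1-\xi_2=1$, $\dot\xi_1=\dot\xi_2$ and $\dot\zeta_1=\dot\zeta_2$, the quadratic part of $L$ is
\begin{align*}
&\frac{|\dot h_y|^2}{2b}+2b\Big|\dot\zeta_2-\frac{\bar\xi}{b}\dot h_y\Big|^2+\frac2b\Big(\dot\xi_2-\frac{\bar\xi}{b}\dot b\Big)^2+2\eps^{-4}bu_1u_2\dot z_2^2\\
&+\sum_{j\ge3}\Big(b|\dot\zeta_j|^2+\frac{\dot\xi_j^2}{b}+\eps^{-4}b(a_{1j}u_1^2+a_{2j}u_2^2)\dot z_j^2\Big)\\
&+\frac{\dot b^2}{2b^3}+2\eps^{-4}u_1u_2S\,\dot z_2\dot b+\eps^{-4}bS^2\dot z_2^2.
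\end{align*}
With $\alpha_1=b^{-3/2}\dot b$ and $\alpha_2=\eps^{-2}b^{1/2}S\dot z_2$, the last line is $\frac12\alpha_1^2+2\kappa\alpha_1\alpha_2+\alpha_2^2$. By \eqref{1d},
\[
\kappa=\eps^{-2}u_1u_2b=\frac{UV}{U'-V'}\le\frac12.
\]
Hence that line is at least $(\alpha_1^2+\alpha_2^2)/6$. Since $\eps^{-2}S\ge c\,\omega$ and $\bar\xi$ is bounded, the whole form controls $|\dot Z|^2$.
\end{proof}

Set $\cA=-L_b$ and $\nu=\nabla w/|\nabla w|=(-h_y,1)/\sqrt{1+|h_y|^2}$. From \eqref{L} and the first component of \eqref{EL},
\begin{equation}\label{A}
\cA=|\nabla w|^2\sum_i\xi_i^2-\sum_i|\zeta_i|^2-P,\qquad\pa_t\cA=\dv_yL_{h_y}+g_1.
\end{equation}
The field $\mf X=\cA^{1/2}\nu$ is a smooth function of $\cJ\mf u$. Like $\mf q$, it equals $q$ when $\cJ\mf u=J_q(\tau)$.

\begin{lemma}\label{lem:holder}
There are $\delta_1,\rho_1>0$ such that the following holds. If $\mf u$ is $\delta_1$-flat and $|f_i|\le M$, then for $x,\tilde x\in B_{\rho_1}$
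\[
|\mf q(x)-\mf q(\tilde x)|\le C_M|x-\tilde x|^{1/2}+C\sup_{B_1}|\cJ\mf u-J_{\mf q}(w/\eps)|.
\]
\end{lemma}

\begin{proof}
Choose $\delta_1$ so that $A=L_{ZZ}(t,Z)$ is within $\delta_{2N}$ of $L_{ZZ}(t,Z_0(t))$. The function $\phi=\pa_{y_l}\mf z$ is bounded by $C$, and it is locally Lipschitz because $\mf u\in C^2$. By \eqref{EL},
\[
\int A\,\cD\phi\cdot\cD\varphi=-\int\mf g\cdot\pa_{y_l}\varphi.
\]
Proposition \ref{prop:Lp} bounds $\nabla_yZ$ in $L^{2N}$ on a ball of fixed radius. Hence $h_y$ is bounded in $W^{1,2N}$, and by \eqref{A} so is $\cA$. Therefore $\mf X$ is bounded in $C^{0,1/2}$. Finally, $|\mf X-\mf q|\le C|\cJ\mf u-J_{\mf q}(w/\eps)|$.
\end{proof}

\subsection{Flatness at a fixed scale}

\begin{proposition}\label{prop:conv}
Locally uniformly in $B$, we have $\mf q_\beta\to\nabla w_\infty$ and
\begin{equation}\label{Jconv}
\cJ\mf u_\beta-J_{\nabla w_\infty}(w_\beta/\eps)\to0.
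\end{equation}
\end{proposition}

\begin{proof}
Fix $\delta\in(0,1/4)$ such that $|q-e_N|\le\delta$ implies $|J_q(\tau)-J_{e_N}(\tau)|\le\delta_1/2$ for all $\tau$. For $x\in B$, let $\rho_\beta(x)$ be the largest $r\le(R_0-|x|)/2$ such that
\[
|\mf q_\beta-\mf q_\beta(x)|\le\delta|\mf q_\beta(x)|\qquad\text{in }B_r(x).
\]
Consider $\mf u_\beta(x+r\,\cdot)/(ar)$ with $r=\rho_\beta(x)$ and $a=|\mf q_\beta(x)|$. By Proposition \ref{prop:point}(a), for $\beta$ large it is $\delta_1$-flat after a rotation, and its reaction terms are bounded by $Cr\Lambda$. Lemma \ref{lem:holder} gives, uniformly in $x$,
\begin{equation}\label{equi}
\frac{|\mf q_\beta(\tilde x)-\mf q_\beta(x)|}{|\mf q_\beta(x)|}\le C\Big(\frac{|\tilde x-x|}{\rho_\beta(x)}\Big)^{1/2}+o(1)\qquad\text{if }|\tilde x-x|<\rho_1\rho_\beta(x).
\end{equation}

The number $M_\beta=\sup_B(R_0-|x|)/\rho_\beta(x)$ is finite, since $\mf q_\beta$ is continuous and nonzero on $\bar B$. Suppose that $M_\beta\to\infty$. Choose $x_\beta$ where the quotient is at least $M_\beta/2$, and let $r_\beta=\rho_\beta(x_\beta)$. Then $r_\beta=o(R_0-|x_\beta|)$, and $\rho_\beta\ge r_\beta/4$ on $\bar B_{r_\beta}(x_\beta)$. By \eqref{equi}, a subsequence of
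\[
Q_\beta=\mf q_\beta(x_\beta+r_\beta\,\cdot)/|\mf q_\beta(x_\beta)|
\]
converges uniformly on $\bar B_1$ to a continuous, nowhere vanishing field $Q$. The maximality of $r_\beta$ gives $\max_{\bar B_1}|Q-Q(0)|=\delta$. But $Q$ is constant by Proposition \ref{prop:point}(c), a contradiction.

Thus $\rho_\beta$ is bounded below on compact subsets of $B$. By Proposition \ref{prop:point}(b), $\mf q_\beta$ is then locally bounded, and by \eqref{equi} it converges locally uniformly to $\nabla w_\infty$. Now \eqref{Jconv} follows from Proposition \ref{prop:point}(a).
\end{proof}

\subsection{Higher regularity}
By \eqref{Jconv}, after a fixed rescaling we may assume that $B_2\subset B$, that $\nabla w_\infty(0)=e_N$, and that $\mf u_\beta$ is $\delta_0$-flat for $\beta$ large. The functions $\mf z_\beta$ and $Z_\beta$ are then defined in the ball $\mathcal B$ of radius $\rho_0/2$ about the origin.

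\begin{proposition}\label{prop:high}
Let $m=0$, or assume \emph{(F$_m$)}. Then $\pa_y^\mu Z_\beta$ is bounded in $L^p_\loc(\mathcal B)$ for all $|\mu|\le m+1$ and $p<\infty$. Under \emph{(F$_\infty$)}, every $\pa_y^\mu Z_\beta$ is bounded in $L^\infty_\loc(\mathcal B)$.
\end{proposition}

\begin{proof}
We drop the index $\beta$. By \eqref{Jconv},
\[
|Z(y,t)-Z(\tilde y,t)|\le\varpi(|y-\tilde y|)+o(1)
\]
for a fixed modulus of continuity $\varpi$. So, given $p$, Proposition \ref{prop:Lp} applies to $A=L_{ZZ}(t,Z)$ on all balls of a fixed small radius, for $\beta$ large. We take $A_0(t)=A(\tilde y,t)$, with $\tilde y$ the $y$-coordinate of the centre. For each fixed $\beta$ we have $\mf u\in W^{m+2,p}_\loc$. This justifies the differentiations below and takes care of finitely many values of $\beta$.

The claim holds for $\mu=0$. Suppose that it holds, for all $p$, up to order $j\le m$. Let $\pa_y^\mu=\pa_{y_l}\pa_y^{\mu'}$ with $|\mu'|=j$, and let $\phi=\pa_y^\mu\mf z$. The chain rule gives
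\[
\pa_y^\mu[L_Z(t,Z)]=A\,\cD\phi+F_\mu,
\]
and \eqref{EL} becomes
\begin{equation}\label{diff}
\int(A\,\cD\phi+F_\mu)\cdot\cD\varphi=-\int\pa_y^{\mu'}\mf g\cdot\pa_{y_l}\varphi.
\end{equation}
Each of $\phi$, $F_\mu$ and $\pa_y^{\mu'}\mf g$ is a polynomial, with bounded coefficients, in $y$-derivatives of $Z$ of order at most $j$. They are therefore bounded in every $L^p_\loc$. Proposition \ref{prop:Lp} gives the same bound for $\cD\phi=\pa_y^\mu Z$.

Now assume (F$_\infty$). By the Sobolev embedding in $y$, all $y$-derivatives of $Z$, $L_Z(t,Z)$ and $\mf g$ are locally bounded in $L^\infty_yL^2_t$. By Morrey's inequality, all $y$-derivatives of $\nabla_y\mf z$ are locally bounded. Suppose that the $y$-derivatives of $Z$ of order less than $|\mu|$ are locally bounded. Then so is $F_\mu$. Equation \eqref{diff} has the form \eqref{lin} with $g=\pa_y^\mu\mf g$, so \eqref{slice} and Lemma \ref{lem:ode} bound $\pa_y^\mu Z$.
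\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:reg} and \ref{thm:exact}]
By \eqref{flat}, in $B_1$ we have $\Gamma_\beta=\{w_\beta=0\}$ and $\Sigma_\beta=\emptyset$. In a small fixed cylinder, this set is the graph of $\gamma_\beta=h_\beta(\cdot,0)$, and $|\nabla\gamma_\beta|\le C\delta_0$. Since $w_\beta\to w_\infty$ uniformly and $\pa_Nw_\beta\ge1/2$, the graphs converge uniformly to $\Gamma$.

By Proposition \ref{prop:high}, $\pa_y^\mu h_\beta$ is bounded in $W^{1,p}_\loc(\mathcal B)$ for $|\mu|\le m+1$ and all $p<\infty$. Hence $\gamma_\beta$ is bounded in $C^{m+1,\alpha}$ for every $\alpha<1$, and it converges in these spaces by compactness. Theorem \ref{thm:exact} follows from Proposition \ref{prop:conv}, by evaluating \eqref{Jconv} where $w_\beta=0$.
\end{proof}

\section{Decay estimates across the singular set}\label{sec:sing}

In this section we assume (F$_\infty$).

\subsection{Approximation away from singular points}

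\begin{proposition}\label{prop:local}
Suppose that $|f_{i,\beta}(x,u_{i,\beta})|\le\Lambda_\beta u_{i,\beta}$ with $\Lambda_\beta\le\Lambda$, and let $x_0\in\Omega\setminus\Sigma$. There are a neighbourhood $D$ of $x_0$ and $\mf v_\beta\in\cS(D)$ such that $|\mf u_\beta-\mf v_\beta|\le C(\beta^{-1/4}+\Lambda_\beta)$ in $D$, for $\beta$ large.
\end{proposition}

\begin{proof}
If $x_0\notin\Gamma$, then by \eqref{decay} all components but one are exponentially small, and we take the harmonic replacement of the remaining one. If $x_0\in\mathcal R$, we use the setting of Proposition \ref{prop:high} and drop the index $\beta$. For $j\ge2$ we have $z_j\le C/\omega\le C\eps$. It is therefore enough to find a harmonic function within $C(\eps+\Lambda_\beta)$ of $w$, and to take its positive and negative parts.

\smallskip\noindent\textbf{Step 1)} \emph{The vector $\Theta=(\nabla z_j,\omega z_j)_{j\ge2}$ satisfies $|\Theta|+|\nabla_y\Theta|\le Ce^{-c|t|/\eps}$.}

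Let $x$ be a point near $x_0$ with $t=w(x)\ge\eps$. In $B_{t/6}(x)$ we have $t/2\le u_1\le Ct$. Hence, for $j\ge2$,
\[
c\,\eps^{-4}t^2u_j\le\Delta u_j\le C\eps^{-4}t^2u_j.
\]
By \eqref{decay}, $u_j\le C\eps e^{-ct^2/\eps^2}$ in $B_{t/12}(x)$, and gradient estimates give the bound on $\Theta$. The case $t\le-\eps$ is symmetric, and the case $|t|\le\eps$ is trivial. Since $\nabla_y^2\Theta$ is bounded, interpolation in $y$ gives the bound on $\nabla_y\Theta$.

\smallskip\noindent\textbf{Step 2)} \emph{The field $\mf X=\cA^{1/2}\nu$ satisfies $|\dv\mf X|\le C(e^{-c|t|/\eps}+\Lambda_\beta)$.}

Let $W=\sqrt{1+|h_y|^2}$. When $\Theta=0$ we have $L=W^2/b$. By Step 1 and Proposition \ref{prop:high}, the differences
\[
\cA^{1/2}-W/b\qquad\text{and}\qquad L_{h_y}-2h_y/b
\]
are $O(e^{-c|t|/\eps})$, together with their $y$-gradients. The field $\mf X$ is Lipschitz by \eqref{A}. Changing variables,
\[
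b\,\dv_x\mf X=\pa_t(\cA^{1/2}W)-\dv_y\big(b\cA^{1/2}h_y/W\big).
\]
Up to errors $O(e^{-c|t|/\eps}+\Lambda_\beta)$, the last divergence equals $\Delta_yh$. Up to errors of the same size, \eqref{A} gives
\[
\pa_t(\cA^{1/2}W)=b\,\dv_y(h_y/b)+h_y\cdot\nabla_yb/b=\Delta_yh.
\]
The two terms cancel, which proves the claim.

\smallskip\noindent\textbf{Step 3)} \emph{Conclusion.}

The field $\mf Y=\nabla w-\mf X$ is normal to the level sets of $w$. Since $|\nabla w|=W/b$, we have $|\mf Y|\le Ce^{-c|t|/\eps}$. Let $\mathcal G$ be the fundamental solution of $\Delta$, let $D$ be a small ball about $x_0$, and set
\[
\psi(x)=\int_D\big(\mathcal G(x-\tilde x)\dv\mf X(\tilde x)+\nabla\mathcal G(x-\tilde x)\cdot\mf Y(\tilde x)\big)\,d\tilde x.
\]
Then $w-\psi$ is harmonic in $D$. The level sets of $w$ are graphs with bounded $C^2$ norms. For $\tilde x\in\{w=t\}$ and $d=|x_N-h(x',t)|$, we thus have
\[
|\nu(\tilde x)\cdot(x-\tilde x)|\le C(d+|x'-\tilde x'|^2),\qquad|x-\tilde x|\ge c(d+|x'-\tilde x'|).
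\]
So the integrals of $|\mathcal G|$ and $|\nabla\mathcal G\cdot\nu|$ over $\{w=t\}\cap D$ are bounded uniformly in $x$ and $t$. The coarea formula gives $|\psi|\le C(\eps+\Lambda_\beta)$.
\end{proof}

\subsection{Approximation across singular points}
With $H=H(\mf u_\beta,x,r)$, define
\[
\kappa_\beta(x,r)=(\beta r^2H)^{-1/4}+\Lambda r^2,\qquad e_\beta(x,r)=\inf_{\mf v\in\cS(B_r(x))}\ \sup_{B_r(x)}|\mf u_\beta-\mf v|_1.
\]
Both $\kappa_\beta$ and $e_\beta/H^{1/2}$ are invariant under rescaling.

\begin{proposition}\label{prop:global}
Let $B^*$ be admissible. There is $M$ such that, for $\beta$ large,
\[
e_\beta(x,r)\le M\kappa_\beta(x,r)H(\mf u_\beta,x,r)^{1/2}\qquad\text{whenever }B_{2r}(x)\subset B^*.
\]
\end{proposition}

\begin{proof}
Taking $\mf v=\mf0$ gives $e_\beta\le CH^{1/2}$. So the best constant $M_\beta$ is finite for each $\beta$. Suppose that it tends to infinity along a subsequence, which we index by $n$. Choose balls on which the ratio is at least $M_n/2$, and let $\mf u_n$ be the corresponding rescalings \eqref{resc}, defined in $B_2$. Then $\kappa_n:=\kappa_n(0,1)\le C/M_n\to0$. Hence $\mf u_n$ converges to a nontrivial $\mf v\in\cS(B_2)$, whose singular set we call $\Sigma$.

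Writing $f_{i,\beta}=s\,c_{i,\beta}(x,s)$, we see that the rescaled nonlinearities $r^2s\,c_{i,\beta}(x+r\,\cdot,H^{1/2}s)$ satisfy (F$_\infty$). Thus Proposition \ref{prop:local} applies to $\mf u_n$, with error $C\kappa_n$.

Let $\pi_i(\mf u)=(u_i-\sum_{j\ne i}u_j)^+$, a Lipschitz retraction onto $\mathbb T$. Let $\mf v_n\in\cS(B_1)$ have boundary values $\pi(\mf u_n)$. Set
\[
K_n=\max_{\bar B_1}|\mf u_n-\mf v_n|_1\ge M_n\kappa_n/2,\qquad d_n=|\mf u_n-\mf v_n|_1/K_n.
\]
For $x\in\bar B_1$ and $\rho\le1/2$, let $\theta(x,\rho)=\limsup_ne_n(x,\rho)/K_n$. If $x\notin\Sigma$, then $\theta(x,\rho)=0$ for small $\rho$, by Proposition \ref{prop:local} and $M_n\to\infty$. If $x\in\Sigma$, then $H(\mf v,x,\rho)\le C\rho^3$ by (S2) and (S3). Since $B_{2\rho}(x)\subset B_2$, the definition of $M_n$ gives
\begin{equation}\label{theta}
\theta(x,\rho)\le2\rho^{-1/2}H(\mf v,x,\rho)^{1/4}+2\rho^2H(\mf v,x,\rho)^{1/2}\le C\rho^{1/4}.
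\end{equation}
In both cases $\theta(x,\rho)\to0$ as $\rho\to0$.

The distance between two elements of $\cS$ is subharmonic. Therefore:
\begin{itemize}
\item[($*$)] in $B_\rho(x)\cap\bar B_1$, the function $d_n$ is within $\theta(x,\rho)+o(1)$ of a continuous function that is subharmonic in the interior.
\end{itemize}
Moreover $d_n\le C\theta(x,\rho)+o(1)$ on $B_\rho(x)\cap\pa B_1$. For $x\in\pa B_1$, we compare the subharmonic function in ($*$) with the harmonic measure of $\pa B_{\rho/2}(x)$ in $B_{\rho/2}(x)\cap B_1$, and then let $\rho\to0$. This gives
\begin{equation}\label{bdry}
d_n(x_n)\to0\qquad\text{whenever }x_n\to x\in\pa B_1.
\end{equation}

Let $d\ge0$ be a weak$^*$ limit of $d_n$ in $L^\infty(B_1)$. By ($*$), $\Delta d\ge0$ in $B_1\setminus\Sigma$. We show that this holds in all of $B_1$. Let $0\le\varphi\in C_c^\infty(B_1)$ and $\eta>0$. As $\dim\Sigma\le N-2$, the partition of unity of Harvey and Polking \cite[Lemma 3.1]{HP} provides finitely many nonnegative $\chi_i\in C_c^\infty(B_{\rho_i}(x_i))$, with $x_i\in\Sigma\cap\bar B_1$, such that
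\[
\sum_i\rho_i^{N-7/4}<\eta,\qquad|D^j\chi_i|\le C\rho_i^{-j}\quad(j\le2),\qquad\sum_i\chi_i\le1,
\]
and $\sum_i\chi_i=1$ near $\Sigma\cap\operatorname{supp}\varphi$. By ($*$) and \eqref{theta},
\[
\int d\,\Delta\varphi\ge\sum_i\int d\,\Delta(\varphi\chi_i)\ge-C_\varphi\sum_i\rho_i^{1/4}\rho_i^{N-2}\ge-C_\varphi\eta.
\]
So $d$ is subharmonic in $B_1$, and \eqref{bdry} implies $d=0$.

Finally, take points $x_n\to\bar x$ with $d_n(x_n)=1$. By \eqref{bdry}, $\bar x\in B_1$. For small $\rho$, ($*$) and the mean value inequality give
\[
1\le\frac1{|B_{\rho/2}|}\int_{B_{\rho/2}(x_n)}d_n+2\theta(\bar x,\rho)+o(1)\longrightarrow2\theta(\bar x,\rho).
\]
This is false when $\rho$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Apply Proposition \ref{prop:global} with $\Lambda=0$ and $B^*=B_{2r}(x)$.
\end{proof}

\subsection{Decay on the singular part of the interface}
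Let $B^*$ be admissible, with radius $4\bar r$. We consider points $x\in\Sigma_\beta$ within distance $\bar r$ of its centre, and we write $H(r)=H(\mf u_\beta,x,r)$ and $\kappa(r)=\kappa_\beta(x,r)$.

\begin{lemma}\label{lem:dini}
There is $\kappa_0>0$ such that, if $r\le\bar r$ and $\kappa(r)\le\kappa_0$, then
\[
H(r/4)\le\tfrac18\big(1+\kappa(r)^{1/5}\big)H(r/2).
\]
\end{lemma}

\begin{proof}
Otherwise there are rescalings $\mf u_n$ as in \eqref{resc}, with $\kappa_n\to0$ and with $0$ in the singular part of their interface, such that
\begin{equation}\label{contra}
H_n(1/4)>\tfrac18(1+\kappa_n^{1/5})H_n(1/2),\qquad H_n(1/2)\ge c.
\end{equation}
By Lemma \ref{lem:alm}(b), their frequency is at most $3/2+o(1)$ at some radius in $(1/4,1/2)$. By Lemma \ref{lem:alm}(a), the same holds at all radii $\rho\le1/4$. Then (b) gives $H_n(\rho)\ge c\rho^7$.

Let $\sigma_n=\kappa_n^{1/4}$. The functions $\mf u_n(\sigma_n\,\cdot)/H_n(\sigma_n)^{1/2}$ have competition parameter at least $c\kappa_n^{-4}\sigma_n^9\to\infty$. They converge to a nontrivial $\mf v\in\cS(\R^N)$ with $\mf v(0)=\mf0$ and $\cN(\mf v,0,\cdot)\le3/2$. By Theorem \ref{thm:reg}, $0$ is not a regular point of $\mf v$. So $\mf v$ is homogeneous of degree $3/2$.

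Proposition \ref{prop:global} gives $\mf v_n\in\cS(B_1)$ with $|\mf u_n-\mf v_n|\le C\kappa_n$. Since $H_n(\sigma_n)^{1/2}\ge c\kappa_n^{7/8}$, also $\mf v_n(\sigma_n\,\cdot)/H_n(\sigma_n)^{1/2}\to\mf v$ locally uniformly.

We claim that $\mf v_n$ has a singular point $x_n\in B_{\sigma_n}$ for $n$ large. If not, $|\mf v_n|$ is locally the modulus of a harmonic function in $B_{\sigma_n}$, and this function is unique up to sign. As the ball is simply connected, the representation is global. In the limit, $|\mf v|$ is the modulus of a harmonic function in $B_1$. This is impossible, because $3/2$ is not an integer.

By (S2) and (S3), $H(\mf v_n,x_n,1/4)\le\frac18H(\mf v_n,x_n,1/2)$. The $\mf v_n$ are uniformly Lipschitz in $B_{3/4}$. Replacing $x_n$ by $0$ and $\mf v_n$ by $\mf u_n$, we obtain
\[
H_n(1/4)\le\tfrac18H_n(1/2)+C\kappa_n^{1/4}.
\]
This contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
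By a covering argument, it suffices to consider points $x$ as above. Let $\ell=\ell_\beta(x)$. By \eqref{ell},
\[
\kappa(r)\le(\ell/r)^{1/4}+\Lambda r^2\qquad\text{for }\ell\le r\le\bar r.
\]
Fix $r_0\le\bar r$ with $\Lambda r_0^2\le\kappa_0/2$. Lemma \ref{lem:dini} applies at all radii $r_j=2^{-j}r_0\ge(2/\kappa_0)^4\ell$, and the sum of $\kappa(r_j)^{1/5}$ over these radii is bounded independently of $\beta$ and $x$. Multiplying the resulting inequalities and using \eqref{doub}, we get $H(\ell)\le C\ell^3$.

Since $\beta\ell^2H(\ell)=1$, this gives $H(\ell)\le C\beta^{-3/5}$. Finally, $|\mf u_\beta(x)|^2\le CH(\ell)$, because the rescalings \eqref{resc} are bounded.
\end{proof}

\end{document}
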